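\documentclass[a4paper,abstracton]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\FF}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CY}{\mathcal Y}
\newcommand{\MM}{\mathfrak M}
\newcommand{\et}{\text{\'et}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
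\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}

\title{A reconstruction theorem for Cartier crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We classify varieties over algebraically closed fields of characteristic $p>0$ up to equivalence of their derived categories of Cartier crystals, or equivalently of constructible $\FF_p$-sheaves. No tensor product and no $t$-structure is given. A variety of positive dimension which is not an affine curve is determined up to perfection, and so is its ground field. For proper curves this rests on a Torelli theorem for the Hasse-Witt invariants of branched cyclic covers. The category of a smooth affine curve, by contrast, depends only on the first Betti number and the cardinality of the ground field.
\end{abstract}

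\addsec{Introduction}

Cartier crystals on a variety $X$ of characteristic $p$ are coherent sheaves $M$ with a map $F_*M\to M$, taken up to nilpotence \cite{BB11}. Although they are defined in terms of $\CO_X$, they are topological objects. Building on Emerton and Kisin \cite{EK04}, Schedlmeier \cite{Sch18} constructed an anti-equivalence between their derived category and $D^b_c(X_{\et},\FF_p)$ when $X$ embeds into a smooth variety, and Baudin \cite{Bau23} removed the embedding. The category therefore depends only on the perfection $X^{\perf}$. In this paper we determine what else it forgets. Over an algebraically closed field, and in positive dimension, the answer is that nothing else is lost unless $X$ is an affine curve.

We recall what is known for other categories of sheaves. Gabriel \cite{Gab62} recovered a Noetherian scheme from its abelian category of coherent sheaves. For the derived category this fails in general, and Bondal and Orlov \cite{BO01} proved it for smooth projective varieties with ample canonical or anticanonical bundle. The categories in the complex Riemann-Hilbert correspondence remember less: on a compact Riemann surface they see only the genus. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS20} recovered the Zariski topology from the abelian category of constructible \'etale sheaves, and showed that in characteristic zero this topology often determines the variety. Castle and O'Gorman \cite{CO26} proved that it determines the perfected normalization of a quasi-projective variety of dimension at least two over an \emph{uncountable} algebraically closed field of any characteristic. The topology cannot suffice in general. All curves over a given algebraically closed field are homeomorphic, and so are many surfaces over $\overline{\FF}_p$ \cite{WK81}. Finally, the whole \'etale topos determines the perfection over infinite finitely generated fields \cite{CHW24}, by an argument which uses the arithmetic of the ground field.

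Our starting point is a feature of $\FF_p$-cohomology which is usually seen as a defect: it is infinite on affine varieties. In Section 2 we use this to recognize skyscraper sheaves inside the triangulated category. Every equivalence then induces a homeomorphism $h$ and is $t$-exact up to a shift. In Section 3 we show, in dimension at least two, that $h$ preserves pencils and is therefore algebraic. Pencils are detected by Kummer characters, as in the birational anabelian geometry of Bogomolov and Tschinkel \cite{BT08}.

Proper curves, treated in Section 4, are the most delicate case. There $h$ is a priori just a bijection, and without a tensor product we can neither multiply characters nor read off their local monodromy. We can, however, count the characters which are ramified at a given finite set and have a given Hasse-Witt invariant. Such invariants were used by Tamagawa \cite{Tam03} in a setting where the fundamental group is available. Our counts single out a divisor in a power of the curve. We determine its behavior as branch points collide, and deduce that every bijection preserving it is algebraic. This step uses the restricted trichotomy theorem of model theory \cite{HS17,CHY24}, following a strategy due to Zilber \cite{Zil14} which also underlies \cite{CO26}. In Section 5 we show that Cartier crystals on a smooth curve form a hereditary category, and we compute its quiver when the curve is affine.

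Together these steps give the following classification.

\begin{theorem*}
Let $X$ and $Y$ be varieties of positive dimension over algebraically closed fields $k$ and $k'$ of characteristic $p$.
\begin{enumerate}
\item[(a)] Suppose that $X$ is not an affine curve. Then $D^b(\Crys(X))$ and $D^b(\Crys(Y))$ are equivalent if and only if $X^{\perf}$ and $Y^{\perf}$ are isomorphic as schemes. Every equivalence acts on supports through such an isomorphism.
\item[(b)] Suppose that $X$ is an affine curve. Then the two categories are equivalent if and only if $Y$ is an affine curve, $|k|=|k'|$, the normalizations have the same first Betti number, and for each $b\ge2$ the two curves have the same number of points with $b$ branches.
\item[(c)] Every equivalence restricts, after a shift, to an equivalence $\Crys(X)\to\Crys(Y)$.
\end{enumerate}
\end{theorem*}

\begin{corollary*}
A smooth projective curve over an algebraically closed field of characteristic $p$ is determined, as a scheme, by its abelian category of Cartier crystals.
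\end{corollary*}

There is no assumption on the singularities, the canonical bundle or the size of the field. We do not claim that an equivalence is itself isomorphic to a direct image functor.

\section*{Notation and conventions}

Throughout, $k$ and $k'$ are algebraically closed fields of characteristic $p>0$. A variety is an integral separated scheme of finite type over such a field, and a curve is a variety of dimension one. Points are closed points unless we say otherwise. ``Almost all'' means all but finitely many, and ``general'' means in a dense open subset. A finite morphism of varieties which is bijective on points induces an isomorphism of perfections.

We write $D(X)=D^b_c(X_{\et},\FF_p)$, and $\Sh(X)$ and $\Perv(X)$ for its subcategories of sheaves and of perverse sheaves. Equivalences of triangulated categories are exact. We put $\Hom^*(K,L)=\bigoplus_i\Hom(K,L[i])$. The \emph{support} of $K\in D(X)$ is the constructible set $\{x\in X(k)\mid K_x\neq0\}$, and $\delta_x$ is the skyscraper sheaf $\FF_p$ at $x$. A \emph{representation} of a curve is a finite continuous $\FF_p$-representation $V$ of the absolute Galois group of its function field. We also regard $V$ as a local system on any small enough open subset. The inertia group at a place $v$ is $I_v$.

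\section{Review of Cartier crystals and of relics}

\subsection{Cartier crystals and constructible sheaves}

Let $\Crys(X)$ be the category of coherent $\CO_X$-modules $M$ with a map $F_*M\to M$, modulo those for which this map is nilpotent. Its objects have finite length and its $\Hom$-sets are finite \cite{BB11}.

\begin{theorem}[\cite{Sch18}, \cite{Bau23}]\label{RH}
For every variety $X$ there is an anti-equivalence between $D^b(\Crys(X))$ and $D(X)$ which is compatible with restriction to open subsets and takes $\Crys(X)$ to $\Perv(X)$.
\end{theorem}

From now on we work in $D(X)$. The cohomology of a constructible $\FF_p$-sheaf vanishes above degree one on an affine variety. On a proper variety it is finite and vanishes above the dimension \cite[X.5, XIV.1]{SGA4}. The groups $I_v$ have $p$-cohomological dimension one.

\begin{lemma}\label{AS}
\begin{enumerate}
\item[(a)] If $U$ is an affine variety of positive dimension, then $H^1(U,\FF_p)$ is infinite.
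\item[(b)] If $V\neq0$ is a finite $\FF_p$-representation of $I_v$, then $H^1(I_v,V)$ has dimension $|k|$.
\item[(c)] Let $U$ be an affine open subset of a smooth proper curve $\Gamma$, and $V$ a local system on $U$. Then $H^1(U,V)\to\bigoplus_{v\in\Gamma\setminus U}H^1(I_v,V)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The group is $\CO(U)/(F-1)$, so we may replace $U$ by a closed curve in it. All large integers occur as pole orders at a place at infinity, and functions with distinct pole orders prime to $p$ are independent modulo $F-1$.

(b) The henselian local field has cardinality $|k|$, which gives the upper bound. As $H^1$ is right exact, we may assume for the lower bound that $V$ is simple. It is then given by a character into some $\FF_q^\times$, of order $n$ say. The group in question is an eigenspace for $\mu_n$ in $k((s))/\{a^q-a\}$, where $s^n$ is a uniformizer. It contains $k\cdot s^{-j}$ for a suitable $j>0$ prime to $p$.

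(c) The cokernel embeds into $H^2(\Gamma,j_*V)=0$, where $j\colon U\to\Gamma$ is the inclusion.
\end{proof}

Let $G$ be a constructible sheaf on a curve, with generic fiber $V$. The groups $H^i_x(G)=\Hom(\delta_x,G[i])$ vanish for $i>2$, and
\begin{equation}\label{local}
0\to H^0_x(G)\to G_x\to\bigoplus_{v|x}V^{I_v}\to H^1_x(G)\to0,\qquad H^2_x(G)=\bigoplus_{v|x}H^1(I_v,V).
\end{equation}
Here the sequence is exact and $v$ runs through the branches at $x$.

\subsection{Relics of algebraically closed fields}

A \emph{$k$-relic} on a variety $X$ is a first-order structure $\MM$ with universe $X(k)$ whose basic relations are constructible. ``Definable'' means definable in $\MM$, with parameters and with quotients by definable equivalence relations allowed. Definable sets and maps are constructible. An infinite definable field is constructibly isomorphic to $k$ \cite[Theorem 4.15]{Poi01}.

\begin{definition}
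The relic $\MM$ is \emph{full} if there are an infinite definable field $\Bbbk$ and a definable injection $X(k)\to\Bbbk^n$.
\end{definition}

The next lemma is the well-known isomorphism theorem for full relics, compare \cite{CO26}.

\begin{lemma}\label{transport}
Let $h$ be an isomorphism from a full $k$-relic on $X$ to a $k'$-relic on $Y$. There are dense open subsets $U\subseteq X$ and $U'\subseteq Y$ and an isomorphism $U^{\perf}\to U'^{\perf}$ which induces $h$ on points.
\end{lemma}

\begin{proof}
Transport $\Bbbk$ and the injection by $h$, and identify the two definable fields with $k$ and $k'$. We get an isomorphism $\sigma\colon k\to k'$ and constructible injections $\iota\colon X(k)\to k^n$ and $\iota'\colon Y(k')\to k'^n$ with $\iota'h=\sigma\iota$. Once $k$ and $k'$ are identified by $\sigma$, the bijection $h$ is constructible. Its graph is therefore finite and radicial over dense open subsets of $X$ and of $Y$.
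\end{proof}

A relic on a curve is strongly minimal, and the Morley rank of a definable set is its dimension. We use the following two facts about such relics.

\begin{theorem}\label{trichotomy}
Let $\MM$ be a $k$-relic on a curve.
\begin{enumerate}
\item[(a)] If $\MM$ is locally modular, then in an elementary extension the canonical base of any stationary type of rank one in two variables has rank at most one \textup{\cite[Section 8.2]{Mar02}}.
\item[(b)] If $\MM$ is not locally modular, there is an infinite definable field \textup{(\cite{HS17}, \cite[Corollary 11.6]{CHY24})}.
\end{enumerate}
\end{theorem}

\section{From equivalences of categories to homeomorphisms}

In this section $\Phi\colon D(X)\to D(Y)$ is an equivalence, for varieties $X$ over $k$ and $Y$ over $k'$.

\subsection{Points and supports}

\begin{lemma}\label{points}
An object $Q\in D(X)$ has finite support if and only if $\Hom^*(K,Q)$ is finite for every $K\in D(X)$.
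\end{lemma}

\begin{proof}
If the support is finite, then $\Hom^*(K,Q)=\bigoplus_x\Hom^*(K_x,Q_x)$. Otherwise let $Z$ be its closure. There is an \'etale map $u\colon U\to X$ such that $Z_U=u^{-1}(Z)$ is an affine variety of positive dimension on which the cohomology sheaves of $Q$ are constant and not all zero. If $\mathcal H^i$ is the highest nonzero one, then $\Hom(u_!\FF_p,Q[i+1])=H^1(Z_U,\mathcal H^i)$. This is infinite by Lemma \ref{AS}.
\end{proof}

\begin{proposition}\label{homeo}
There are a homeomorphism $h\colon X(k)\to Y(k')$ and an integer $n$ such that $(\Phi K)_{h(x)}\cong K_x[n]$ for all $K$ and $x$.
\end{proposition}

\begin{proof}
The indecomposable objects with finite support are the shifts of the $\delta_x$. By Lemma \ref{points} we have $\Phi\delta_x\cong\delta_{h(x)}[n(x)]$ for a bijection $h$ and integers $n(x)$. Since $\Hom^*(K,\delta_x)$ is dual to $K_x$, it follows that $(\Phi K)_{h(x)}\cong K_x[n(x)]$. In particular $h$ and $h^{-1}$ preserve constructible sets.

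A constructible set $Z$ is closed if and only if $\Hom^*(\delta_x,Q)=0$ for all $x\notin Z$ and all $Q$ with support in $Z$. The condition is clearly necessary. If $Z$ is not closed, there is a closed curve $C$ which meets $Z$ in a dense open subset and contains a point $x\notin Z$. By \eqref{local} the constant sheaf on $C\cap Z$, extended by zero, violates the condition. Hence $h$ is a homeomorphism.

Let $C\subseteq X$ be a closed curve and $Q=\Phi(\FF_{p,C})$. This complex lives on the curve $h(C)$ and is generically concentrated in a single degree $-n_C$. Let $x\in C$. By \eqref{local} and Lemma \ref{AS}, the group $\Hom(\delta_x,\FF_{p,C}[i])$ is infinite exactly for $i=2$, and $\Hom(\delta_{h(x)},Q[i])$ is infinite exactly for $i=2-n_C$. Thus $n(x)=n_C$. Any two points are joined by a chain of curves, so $n$ is constant.
\end{proof}

After composing with a shift we assume from now on that $n=0$. We put $P=\Phi(\FF_p)$. This is a sheaf with one-dimensional stalks.

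\begin{corollary}\label{formal}
\begin{enumerate}
\item[(a)] $\Phi$ restricts to equivalences $\Sh(X)\to\Sh(Y)$ and $\Perv(X)\to\Perv(Y)$.
\item[(b)] For every locally closed $Z\subseteq X$, it induces an equivalence $\Phi_Z\colon D(Z)\to D(h(Z))$. These commute with restriction and with extension by zero.
\item[(c)] If $Z$ and $h(Z)$ are smooth varieties, $\Phi_Z$ preserves local systems.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) For both $t$-structures, $D^{\le0}$ is defined by the supports of the cohomology sheaves.

(b) Extension by zero identifies $D(Z)$ with the objects with support in $Z$. Restriction is left adjoint to it if $Z$ is closed, and right adjoint to it if $Z$ is open.

(c) A sheaf on a smooth variety is a local system if and only if its stalks have constant dimension and it has no nonzero subsheaf with nowhere dense support.
\end{proof}

\subsection{Invariants of curves}

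Let $X$ and $Y$ be curves, with normalizations $\nu\colon\Gamma\to X$ and $\nu'\colon\Gamma'\to Y$. By Corollary \ref{formal}, $\Phi$ induces an equivalence $V\mapsto V'$ between their categories of representations which preserves dimensions. Put $a_x(V)=\sum_{v|x}\dim V^{I_v}$.

A character whose values generate $\FF_q$ defines an irreducible representation $V$ with $\End V=\FF_q$ and $\dim_{\FF_q}V=1$. Every such $V$ comes from exactly one Galois orbit of characters. For these $V$, the number $a_x(V)$ records the number of unramified branches at $x$.

\begin{lemma}\label{invariants}
\begin{enumerate}
\item[(a)] We have $a_x(V)=a_{h(x)}(V')$, and $x$ and $h(x)$ have the same number of branches.
\item[(b)] $\Gamma$ and $\Gamma'$ have the same first $\ell$-adic Betti number $b_1$.
\item[(c)] If $X$ is proper, then so is $Y$, and $\nu'^*P$ is a local system.
\end{enumerate}
\end{lemma}

\begin{proof}
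(a) If $j$ is the inclusion of a small open subset not containing $x$, then $a_x(V)=\dim\Ext^1(\delta_x,j_!V)$ by \eqref{local}. The number of branches is the maximum of $a_x(V)/\dim V$.

(b) By (a), the number $(q-1)^{b_1}$ of characters $\pi_1(\Gamma)\to\FF_q^\times$ is preserved for every $q$.

(c) The group $\Hom^*(\FF_p,K)$ is finite for all $K\in D(X)$. So $\Hom^*(\nu'^*P,K)=\Hom^*(P,\nu'_*K)$ is finite for all $K\in D(\Gamma')$. Let $j\colon W\to\Gamma'$ be the largest open subset on which $\nu'^*P$ is a local system $L$. The stalks have dimension one, so the specialization maps vanish at the points outside $W$. Hence $j_!L$ is a direct summand of $\nu'^*P$, and $H^1(W,\FF_p)=\Ext^1(j_!L,j_!L)$ is finite. By Lemma \ref{AS} the curve $W$ is proper.
\end{proof}

\section{Cartier crystals in dimension at least two}

We keep $\Phi$, $h$ and $P$, and assume that $\dim X\geq2$.

\subsection{Compatibility with pencils}

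For a function $f$ on $U\subseteq X$, let $E_f$ be the equivalence relation $f(x)=f(x')$ on $U(k)$.

\begin{lemma}\label{pencil}
Let $f$ be a nonconstant regular function on a dense open $U\subseteq X$, almost all of whose fibers are irreducible. After shrinking $U$, the relation $h(E_f)$ is constructible.
\end{lemma}

\begin{proof}
Put $U'=h(U)$ and $Z_t=h(f^{-1}(t))$. We may assume that $U$ and $U'$ are smooth, that $f$ is a unit and that its nonempty fibers are irreducible. Replacing $\Phi_U$ by $P^{-1}\otimes\Phi_U$, we may assume that it preserves the constant sheaf.

For $n$ prime to $p$, the root $f^{1/n}$ defines a character of $\pi_1(U)$ of order $n$ which is trivial on each fiber. We thus have infinitely many irreducible local systems $V$ with $\dim\End V=\operatorname{rk}V$ which are constant on the fibers. Applying $\Phi_U$, we find infinitely many characters $\pi_1(U')\to\overline{\FF}_p^\times$ which are trivial on every $Z_t$.

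Choose an alteration $a\colon U''\to U'$, where $U''$ is open in a smooth projective variety \cite{dJ96}. Let $U''\to B$ be the Albanese map to a semi-abelian variety. Pull-back of characters along $a$ has finite kernel. By Kummer theory and the finite generation of the N\'eron-Severi group, the characters of the prime-to-$p$ Tate module $T(B)$ have finite index among the prime-to-$p$ characters of $\pi_1(U'')$, see \cite{SS03}. Hence infinitely many characters of $T(B)$ are trivial on every curve contained in some $a^{-1}(Z_t)$.

The generalized Jacobians of the normalizations of these curves map to $B$. Let $B_0$ be the sum of their images. It is already the sum of finitely many of them. If $B_0=B$, their Tate modules would generate an open subgroup of $T(B)$, which is impossible. So $U''\to B/B_0$ is nonconstant, and it has finite image on each $a^{-1}(Z_t)$. Compose it with a rational function and take a nonconstant coefficient of the characteristic polynomial over $k'(U')$. After shrinking, we obtain a nonconstant function $g$ on $U'$ which is constant on each $Z_t$.

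Replace $g$ by the map to the curve whose function field is the algebraic closure of $k'(g)$ in $k'(U')$. After shrinking again, its fibers are irreducible of codimension one. The nonempty $Z_t$ are closed of codimension one and cover $U'$, so they are exactly these fibers. Thus $h(E_f)=E_g$.
\end{proof}

\begin{proposition}\label{generic}
On a dense open subset, $h$ is induced by an isomorphism of perfections.
\end{proposition}

\begin{proof}
Embed a dense open $U\subseteq X$ into $\mathbb P^N$, choose general linear forms $\ell_0,\dots,\ell_N$, and put $x_i=\ell_i/\ell_0$. For $i\geq2$ the functions $x_1$ and $x_i$ are algebraically independent. By Bertini's theorem, Lemma \ref{pencil} applies to each of the functions
\[
x_1,\dots,x_N,\qquad x_1-x_2,\dots,x_1-x_N,\qquad x_1/x_2.
\]
Shrink $U$ accordingly, and let $\MM$ be the relic on $U$ given by their relations $E_f$. By Lemma \ref{transport} it suffices to show that $\MM$ is full.

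Each $U(k)/E_f$ is identified by $f$ with a cofinite subset of $k$. Adding finitely many elements to $U(k)/E_{x_1}$, we get a definable set $\Bbbk$ which is identified with $k$. For almost all $c$, the function $x_1$ has cofinite image on the definable set $x_1-x_i=c$. This makes the map $U(k)/E_{x_i}\to\Bbbk$, $a\mapsto a+c$, definable. So $x_i+c$ is a definable function $U(k)\to\Bbbk$. Using the sets $x_2=c$ instead, we see that $x_1-x_2+c$ and $cx_1/x_2$ are definable for almost all $c$. Comparing two values of $c$ shows that all translations and homotheties of $\Bbbk$ are definable. Hence $x_i$, $x_1-x_2$ and $x_1/x_2$ are definable.

Subtraction and division are therefore definable on a dense open subset of $\Bbbk^2$. Finitely many additive translates of this set cover $k^2$, and finitely many multiplicative translates cover $(k^\times)^2$. So $\Bbbk$ is a definable field, and $(x_1,\dots,x_N)$ is a definable injection.
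\end{proof}

\subsection{Extension to the whole variety}

A similar extension step, for normalizations, occurs in \cite{CO26}.

\begin{theorem}\label{higher}
If $\dim X\geq2$, then $h$ is induced by an isomorphism $X^{\perf}\to Y^{\perf}$.
\end{theorem}

\begin{proof}
Identify $k$ with $k'$, and the perfected function fields with each other, by Proposition \ref{generic}. Fix $x\in X$. Let $Y_0$ be an affine neighborhood of $y=h(x)$ and $\overline Y$ a projective compactification of $Y_0$. Let $Z\subseteq X\times\overline Y$ be the closure of the graph of $h$ over a small dense open subset $U$. We claim that $(x,y)$ is the only point of $Z$ above $x$.

Suppose that $(x,y')\in Z$ with $y'\neq y$, and let $v$ be a divisorial valuation of $k(Z)$ centered at $(x,y')$. Choose coordinates $u_1,\dots,u_n$ on an affine neighborhood $X_0$ of $x$ which vanish at $x$. After raising them to a power of $p$ we can write $u_i=a_i/b$ with $a_i,b\in\CO_{\overline Y,y'}$. The map $u\colon X_0\to\mathbb A^n$ is still closed and injective. Let $W\to\overline Y$ be the blow-up of the $\mathfrak m_{y'}$-primary ideal $(b,a_1,\dots,a_n)+\mathfrak m_{y'}^N$, where $N>v(b)$. The center of $v$ meets the chart on which $b$ generates this ideal. So there is a point $w\in W$ above $y'$ at which all $u_i$ are regular and vanish.

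Shrink $U$ so that $U\subseteq X_0$ and $h(U)\subseteq Y_0\setminus\{y'\}\subseteq W$. As $W$ is projective of dimension at least two, it contains a closed curve $C'$ which passes through $w$, meets $h(U)$ and avoids $y$. Let $C\subseteq X$ be the closure of $h^{-1}(C'\cap h(U))$. The closure of $u(C\cap U)$ contains the origin, so $x\in C$. Since $h$ is a homeomorphism, $y$ lies in the closure of $C'\cap h(U)$. This contradiction proves the claim.

By the claim, $Z$ lies in $X\times Y_0$ over a neighborhood of $x$. So the closure $Z_0$ of the generic graph in $X\times Y$ is proper over that neighborhood, with fiber $\{(x,h(x))\}$ over $x$. As $x$ was arbitrary, $Z_0$ is the graph of $h$, and $Z_0\to X$ is finite and bijective. By symmetry so is $Z_0\to Y$.
\end{proof}

\section{Cartier crystals on proper curves}

\subsection{The divisor of defective branch sets}

Let $\Gamma$ be a smooth proper curve of genus $g$. Fix an integer $l$ which is large in terms of $g$ and $p$, and define $q,e,m,\gamma,N_0$ by the following table.
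\[
\begin{array}{c|ccccc}
 & q & e & m & \gamma & N_0\\ \hline
p>2 & p & p & (p-1)l & g-1+(p-2)l & (p-1)^{2g}\\
p=2 & 4 & 3 & 2l+1 & g-1+l & 2\binom{m}{l-1}3^{2g}
\end{array}
\]

\begin{definition}
Let $S\subset\Gamma$ be a set of $m$ points, and $j$ the inclusion of its complement. Let $N(S)$ be the number of characters $\chi\colon\pi_1(\Gamma\setminus S)\to\FF_q^\times$ which are ramified at every point of $S$ and satisfy $\dim_{\FF_q}H^1(\Gamma,j_!\chi)=\gamma$. We call $S$ \emph{defective} if $N(S)<N_0$.
\end{definition}

We write points of $\Gamma^m$ as $(x_1,\dots,x_e,b)$ with $b\in\Gamma^r$, where $r=m-e$. Note that $e\geq3$.

\begin{proposition}\label{divisor}
We always have $N(S)\leq N_0$. The defective tuples form a closed subset of the space of tuples of distinct points. Their closure $H\subset\Gamma^m$ has pure codimension one and satisfies:
\begin{enumerate}
\item[(H1)] $(z,\dots,z,b)\in H$ for all $z\in\Gamma$ and $b\in\Gamma^r$.
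\item[(H2)] If $x_1,\dots,x_e$ are not all equal, then $(x_1,\dots,x_e,b)\notin H$ for general $b$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof for $p>2$]
The characters ramified exactly at $S=\{x_1,\dots,x_m\}$ correspond to the data of integers $1\le a_i\le p-2$ and a line bundle $L$ with $L^{p-1}\cong\CO(\sum a_ix_i)$. Here $L^{-1}$ is an eigensheaf in the structure sheaf of the associated cyclic cover $\widetilde\Gamma$, and $j_!\chi$ is the kernel of $F-1$ on $L^{-1}$. So $\dim H^1(\Gamma,j_!\chi)$ is the stable rank of $F$ on $H^1(L^{-1})$, a space of dimension $g-1+\deg L\leq\gamma$. It equals $\gamma$ if and only if all $a_i$ are $p-2$ and $F$ is bijective. In particular $N(S)\leq N_0$.

Let $\mathcal B$ be the sheaf of locally exact forms on $\widetilde\Gamma$. The kernel and cokernel of $F$ on $H^1(\CO_{\widetilde\Gamma})$ are $H^0(\mathcal B)$ and $H^1(\mathcal B)$, and these are dual to each other \cite[4.1]{Ray82}. Hence if $F$ fails to be bijective on the eigenspace of a character, $H^0(\mathcal B)$ has nonzero eigenvectors both for this character and for its inverse. Passing to inverses, $S$ is defective if and only if $F$ is not bijective on $H^1(M^{-1})$ for some $M$ with $M^{p-1}\cong\CO(S)$.

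Now let the points collide. The pairs $(x,M)$ with $x\in\Gamma^m$ and $M^{p-1}\cong\CO(\sum x_i)$ form a finite \'etale cover $\CS\to\Gamma^m$. If $s\in H^0(M^{p-1})$ has divisor $\sum x_i$, we have the operator $F_s(\eta)=s\eta^p$ on $H^1(M^{-1})$. Let $H'\subseteq\Gamma^m$ be the image of the zero locus of its determinant. If $x_1=\dots=x_p=z$, then $F_s$ factors through the smaller space $H^1(M^{-1}(z))$. So $H'$ satisfies (H1). We will show that it satisfies (H2). It then has pure codimension one and, being symmetric, contains no diagonal $x_i=x_j$. This gives $H'=H$.

Fix $x_1,\dots,x_p$, not all equal, and let $b$ be the generic point of $\Gamma^r$. Let $K$ be a separable closure of its function field, so that every $M$ is defined over $K$. Suppose that $F_s$ is not bijective over $\overline K$. If $s$ vanishes to order $p-1$ at a point $z$, replace $M$ by $M(-z)$ and remove this zero from $s$. This does not affect bijectivity, because the new operator is bijective on the skyscraper $M^{-1}(z)/M^{-1}$. All multiplicities are now at most $p-2$, so $M^{-1}$ is an eigensheaf for the normalized cover $\widetilde\Gamma\colon y^{p-1}=s$. We obtain nonzero regular, locally exact forms $\alpha$ and $\beta$ on $\widetilde\Gamma$ which transform like $y$ and $y^{-1}$. They can be chosen over $K$, since $H^0(\mathcal B)$ commutes with field extensions.

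Let $t\in k(\Gamma)$ be a separating function. At the point above $b_i$ choose a formal parameter $\zeta$ with $\zeta^{p-1}=t-t(b_i)$. Then
\[
\alpha=(\alpha_0+\alpha_1\zeta^{p-1}+\alpha_2\zeta^{2p-2}+\cdots)\,d\zeta,\qquad
\beta=(\beta_0+\beta_1\zeta^{p-1}+\cdots)\,\zeta^{p-3}d\zeta,
\]
and $\alpha_1=0$ because $\alpha$ is exact. We claim that $\alpha_0\beta_0=0$. To see this we differentiate with respect to $b_i$, in the spirit of \cite{Kob75}.

Let $\partial$ be the $k$-derivation of $K$ with $\partial t(b_i)=1$ and $\partial t(b_j)=0$ for $j\neq i$. Extend it by zero on $k(\Gamma)$, and then to $K(\widetilde\Gamma)$. It commutes with $d/dt$. Write $\alpha=du$ and consider the form $(\partial u)\beta$. At any point we have $u=u_0+u_1$ with $u_0$ regular and $du_1=0$. Then $d\partial u_1=0$, so $(\partial u_1)\beta$ is exact and has no residue. The derivation $\partial$ preserves the local rings at unramified points. It also preserves them at the ramified points not above $b_i$, where it kills a formal parameter. Above $b_i$ we have $\partial\zeta=\zeta^{2-p}$, so that $\partial u_0\equiv\zeta^{2-p}\alpha/d\zeta$ modulo $K[[\zeta]]$. The residue there is $\alpha_0\beta_0$, and the claim follows from the residue theorem.

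Suppose that $\alpha_0$ vanishes for $r_1$ of the points $b_i$ and $\beta_0$ for $r_2$ of them, so $r_1+r_2\geq r$. The canonical degree of $\widetilde\Gamma$ is at most $(p-2)r+A$, where $A=2pg+p^2$. Counting the zeros of $\alpha$ and of $\beta$ gives
\[
2(p-1)r_1\leq(p-2)r+A,\qquad (p-3)r+(p-1)r_2\leq(p-2)r+A.
\]
Hence $2(p-1)r\leq pr+3A$, which is false for large $l$. This proves (H2).
\end{proof}

\begin{proof}[Proof for $p=2$]
A cyclic cover of degree three branched at $S$ has structure sheaf $\CO\oplus L_1^{-1}\oplus L_2^{-1}$. Its multiplication is given by sections $s$ of $L_1^2L_2^{-1}$ and $t$ of $L_2^2L_1^{-1}$, whose divisors $D$ and $E$ partition $S$. We have $\deg L_1+\deg L_2=m$, and we may assume that $\deg L_1\leq l$. The cover gives two characters $\chi$, and $\dim_{\FF_4}H^1(\Gamma,j_!\chi)$ is the stable rank of $F^2$ on $H^1(L_1^{-1})$. The transposes of $F$ are given by the Cartier operator $\mathcal C$:
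\[
\kappa_t=\mathcal C(t\,\cdot)\colon H^0(\omega L_1)\to H^0(\omega L_2),\qquad
\kappa_s=\mathcal C(s\,\cdot)\colon H^0(\omega L_2)\to H^0(\omega L_1).
\]
So the dimension is $\gamma$ if and only if $\deg L_1=l$ and $\kappa_s\kappa_t$ is bijective. The first condition says that $\deg D=l-1$ and $\deg E=l+2$. Given $D$ and $E$, the cover is determined by the cube root $M=L_2L_1^{-1}$ of $\CO(E-D)$, with $L_1=M(D)$. Hence $N(S)\leq N_0$.

Fix a partition of the $m$ indices into $l-1$ of type $D$ and $l+2$ of type $E$. Let $\CS\to\Gamma^m$ be the finite \'etale cover of cube roots $M$, where collisions are allowed. Let $Z'\subset\CS$ be the locus where the points are distinct and $\kappa_s\kappa_t$ is not bijective. Among tuples of distinct points it is locally cut out by one equation. The defective locus is the union of the images of the $Z'$ over all partitions.

In characteristic two the locally exact forms make up a line bundle $\theta$ with $\theta^2\cong\omega$. A section of $\omega L^2$ is killed by $\mathcal C$ if and only if it is the square of a section of $\theta L$. The bundle $\theta M$ has degree $g$. Let $\CS^\circ\subseteq\CS$ be the open subset where $H^0(\theta M)$ is a line $k\cdot u$. If $D$ is reduced and $s\alpha=w^2$, then $w$ is divisible by $s$. So on $\CS^\circ$ the kernel of $\kappa_s$ is spanned by $su^2$ when $D$ is reduced. Let $Z\subseteq\CS^\circ$ be the locus where $su^2$ and the image of $\kappa_t$ fail to span $H^0(\omega L_2)$. Since $h^0(\omega L_2)=h^0(\omega L_1)+1$, it is locally the zero set of a determinant. Over tuples of distinct points it coincides with $Z'\cap\CS^\circ$.

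If $z$ is a multiple point of $E$, the image of $\kappa_t$ consists of sections vanishing at $z$. This has two consequences for a point of $\CS^\circ$.
\begin{enumerate}
\item[(1)] If moreover $z\in D$, the point lies in $Z$.
\item[(2)] If $E-z$ is reduced, $z\notin D$ and $H^0(\theta M(-z))=0$, the point does not lie in $Z$.
\end{enumerate}
The first is clear. In the second case $su^2$ does not vanish at $z$, so we only need $\kappa_t$ to be injective. If $t\alpha=w^2$, then $w$ is a section of $\theta L_2(-E+z)=\theta M^{-1}(z)$. This bundle has degree $g-1$ and is Serre dual to $\theta M(-z)$, so $w=0$.

Prescribe any three coordinates, not all equal. Unless two of them already form a double point $z$ of $E$, let two further coordinates of type $E$ coincide at a general point $z$. Choose the remaining coordinates generally. Then $\CO(E-D-3z)$ is general in $\Pic^0$, so $H^0(\theta M(-z))=0$ for all cube roots $M$. By (2) the whole fiber of $\CS$ lies in the open set $\CS^\circ\setminus Z$. It therefore misses the closures of $Z$ and $Z'$. Taking all partitions, we get (H2), and it follows that $H$ has pure codimension one.

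The same argument shows that no component of $Z$ lies over a diagonal $x_i=x_j$. So $Z$ is contained in the closure of $Z'$. Finally, let $x_1=x_2=x_3=z$ have types $E,E,D$. For general $b$ the fiber of $\CS$ lies in $\CS^\circ$, and hence in $Z$ by (1). This proves (H1).
\end{proof}

\subsection{A Torelli theorem for Hasse-Witt invariants}

Let $X$ be a proper curve with normalization $\nu\colon\Gamma\to X$. Let $R_X\subset X(k)^m$ be the set of tuples of distinct points which have a defective lift to $\Gamma$. It is constructible.

\begin{proposition}\label{full}
The relic $\MM=(X(k),R_X)$ is full.
\end{proposition}

\begin{proof}
We identify the smooth locus of $X$ with its preimage in $\Gamma$. We now write points of $\Gamma^m$ also as $(x_1,x_2,w)$. Let $H_0$ be an irreducible component of $H$ containing all $(z,\dots,z,b)$. No coordinate is constant on $H_0$. If $H_0$ were a union of fibers of the projection which forgets $x_2$, it would contain all $(z,x_2,z,\dots,z,b)$, contrary to (H2). So this projection is surjective and generically finite on $H_0$.

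\emph{Step 1: $\MM$ is not locally modular.} Suppose that it is. Let $(x_1,x_2,w)$ be a generic point of $H_0$ in a large algebraically closed extension of $k$. The pair $(x_1,x_2)$ has rank one over $k$ and $w$, and its locus over $\overline{k(w)}$ is a curve. By Theorem \ref{trichotomy}(a) this curve is defined over a field of transcendence degree at most one over $k$. So it is a fiber of a family $\CY\subset\Gamma^2\times T$, where $T$ is a smooth proper curve over $k$ and $\CY$ is an integral closed surface dominating $T$.

The conditions $(x_1,x_2)\in\CY_t$ and $\CY_t\times\{w\}\subseteq H$ define a closed subset of $\Gamma^m\times T$, because $\CY\to T$ is flat. Its image in $\Gamma^m$ is closed and contains $H_0$. Choose $z$ such that only finitely many curves through $(z,z)$ are components of fibers $\CY_t$. This is possible because $\CY\to\Gamma^2$ either has a curve as its image or has only finitely many infinite fibers. On each of these curves pick a point $y_i\neq(z,z)$. By the choice of $H_0$, for every $b$ there is an $i$ with $(y_i,z,\dots,z,b)\in H$. This contradicts (H2).

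\emph{Step 2: definable functions.} By Theorem \ref{trichotomy}(b) there is an infinite definable field, which we identify with $k$. As $\MM$ is strongly minimal, there is a definable finite-to-finite correspondence between cofinite subsets of $X(k)$ and of this field. Taking elementary symmetric functions, we get a definable map $X(k)\to k$ with infinite image. The definable maps $X(k)\to k$, modulo changes on finite sets, form a perfect subfield of $k(\Gamma)^{\perf}$ which strictly contains $k$. It is therefore of the form $k(\Delta)^{\perf}$, for a finite separable map $\pi\colon\Gamma\to\Delta$ of smooth proper curves. It suffices to show that $\pi$ has degree one. Indeed, the coordinates of a birational embedding of $X$ are then definable, and one more function separates the finitely many remaining points.

\emph{Step 3: $\pi$ has degree one.} Otherwise let $\Gamma_1$ be a component of $\Gamma\times_\Delta\Gamma$ other than the diagonal. Fix a nonconstant $f\in k(\Delta)$. For general $w$ and almost all $x$, the set
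\[
A_w(x)=\{f(y)\mid(x,y,w)\in R_X\}
\]
is finite, of a size independent of $x$. Its elementary symmetric functions are definable functions of $x$. Hence $A_w(x_1')=A_w(x_1)$ for almost all $(x_1',x_1)\in\Gamma_1$. Consider
\[
H_1=\{(x_1',x_1,x_2,w)\mid(x_1',x_1)\in\Gamma_1,\ (x_1,x_2,w)\in H_0\},
\]
which is finite and flat over $H_0$. Every component of its general fiber over $w$ dominates $\Gamma_1$. So at a dense set of points of $H_1$ there is an $x_2'\in\Gamma$ with $(x_1',x_2',w)\in H$ and $f(x_2')=f(x_2)$ in $\mathbb P^1$. This condition is closed, so it holds on all of $H_1$.

Fix $(z',z)\in\Gamma_1$ with $z'\neq z$. For every $b$ we obtain a point $z''$ of the finite set $f^{-1}(f(z))$ with $(z',z'',z,\dots,z,b)\in H$. This again contradicts (H2).
\end{proof}

\begin{theorem}\label{torelli}
Let $X$ and $Y$ be proper curves over $k$ and $k'$ whose normalizations have the same genus. Every bijection $h\colon X(k)\to Y(k')$ with $h(R_X)=R_Y$ is induced by an isomorphism $X^{\perf}\to Y^{\perf}$.
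\end{theorem}

\begin{proof}
By Proposition \ref{full} and Lemma \ref{transport}, $h$ agrees almost everywhere with an isomorphism between the perfected normalizations. Use it to identify them, and to identify $k$ with $k'$. The two divisors $H$ then agree, since defectiveness depends only on the \'etale site. We have $h\nu=\nu'$ at almost all points of $\Gamma$, and we claim that this holds at every point $z$.

Let $W$ be a component of the divisor $\{v\in\Gamma^{m-1}\mid(z,v)\in H\}$ which contains all $(z,\dots,z,b)$. It is not of the form $\{x_i=c\}$ or $\{x_i=x_j\}$: the indices would have to be at most $e$, with $c=z$, and this contradicts (H2). So a general $v\in W$ has distinct coordinates which avoid any given finite set. For such $v$ we have $(\nu(z),\nu(v))\in R_X$, and hence $(h\nu(z),\nu'(v))\in R_Y$. That is, $(z',v)\in H$ for some $z'$ with $\nu'(z')=h\nu(z)$. One of these finitely many $z'$ works for all $v\in W$. Then $(z',z,\dots,z,b)\in H$ for all $b$, and $z'=z$ by (H2). This proves the claim.

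The graph of $h$ is thus the image of $\Gamma^{\perf}$ in $X\times Y$. It is a closed curve which maps finitely and bijectively to both factors.
\end{proof}

\begin{theorem}\label{proper}
Let $X$ be a proper curve and $\Phi\colon D(X)\to D(Y)$ an equivalence. Then the homeomorphism $h$ of Proposition \ref{homeo} is induced by an isomorphism $X^{\perf}\to Y^{\perf}$.
\end{theorem}

\begin{proof}
By Lemma \ref{invariants}, $Y$ is a proper curve, the genera agree and $\nu'^*P$ is a local system. So $V\mapsto V''=V'\otimes P^{-1}$ is an equivalence between the categories of representations which preserves dimensions and the numbers $a_x$. For a small open subset $j\colon U\to X$ we have
\[
H^1_c(U,V)=\Hom(\FF_p,j_!V[1])\cong\Hom(P,\Phi(j_!V)[1])=H^1_c(h(U),V'').
\]
Let $\tilde\jmath$ be the inclusion of $U$ into $\Gamma$. If $V$ is irreducible and ramified, then
\[
\dim H^1(\Gamma,\tilde\jmath_*V)=\dim H^1_c(U,V)-\sum_{x\in X\setminus U}a_x(V).
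\]
So this dimension is preserved as well.

Let $x_1,\dots,x_m\in X$ be distinct. Consider the characters into $\FF_q^\times$ which are ramified at exactly one branch above each $x_i$ and nowhere else. Applying the above to them, we see that the sum of the $N(S)$ over all lifts $S$ of $(x_1,\dots,x_m)$ is preserved by $h$. So is the number of lifts. Since $N(S)\leq N_0$, the existence of a defective lift is preserved. Thus $h(R_X)=R_Y$, and Theorem \ref{torelli} applies.
\end{proof}

\section{Cartier crystals on affine curves}

\subsection{The quiver of a smooth curve}

Let $\mathcal A$ be an essentially small $\FF_p$-linear abelian category with objects of finite length and finite $\Hom$-sets. Its \emph{species} consists of the simple objects, their endomorphism fields and the bimodules $\Ext^1$ between them. We need the following form of Gabriel's structure theorem.

\begin{theorem}\label{species}
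If $\Ext^2$ vanishes in two such categories, then every isomorphism of their species is realized on simple objects by an equivalence.
\end{theorem}

\begin{proof}
Such a category consists of the finite-dimensional comodules over a basic coalgebra \cite{Tak77}. The coalgebra is hereditary, and its coradical is coseparable because $\FF_p$ is perfect. It is therefore the cotensor coalgebra of its species \cite{JLMS05,Ard06}.
\end{proof}

Let $X$ be a smooth curve. The simple objects of $\Perv(X)$ are the $\delta_x$ and the complexes $\IC(V)=j_*V[1]$. Here $V$ is an irreducible representation, regarded as a local system on an affine open subset $j\colon U\to X$.

\begin{proposition}\label{hereditary}
The groups $\Ext^2$ vanish in $\Perv(X)$. We have $\Ext^1(\delta_x,\delta_y)=0$ and
\[
\Ext^1(\IC(V),\delta_x)=(V^{I_x})^\vee,\qquad\Ext^1(\delta_x,\IC(V))=H^1(I_x,V).
\]
If $X$ is affine, $\Ext^1(\IC(V),\IC(W))$ is free of rank $|k|$ over $\End V\otimes_{\FF_p}\End W$.
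\end{proposition}

\begin{proof}
The statements involving a skyscraper follow from adjunction and \eqref{local}. Put $G=\Hom_{\FF_p}(V,W)$. The sequence $0\to j_!V\to j_*V\to\bigoplus_xV^{I_x}\to0$ yields an exact sequence
\[
0\to\Ext^1(j_*V,j_*W)\to H^1(U,G)\to\bigoplus_{x\in X\setminus U}H^1(I_x,\Hom(V^{I_x},W))\to\Ext^2(j_*V,j_*W)\to0.
\]
The middle map is restriction. It is surjective by Lemma \ref{AS}(c) and the right exactness of $H^1(I_x,-)$. So $\Ext^2$ vanishes.

Suppose that $X$ is affine, and let $\infty$ be a place outside $X$. By Lemma \ref{AS}(c), the group $\Ext^1(j_*V,j_*W)$ surjects onto $H^1(I_\infty,G)$. The ring $\End V\otimes\End W$ is a product of finite fields, and $G$ is free over it. By Lemma \ref{AS}(b) each component of $\Ext^1(j_*V,j_*W)$ has dimension at least $|k|$. Equality holds because $H^1(U,G)$ has cardinality at most $|k|$.
\end{proof}

\subsection{Counting irreducible representations}

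Let $X$ be smooth and affine. The \emph{type} of an irreducible representation $V$ is the triple $(q,n,d)$, where $\End V\cong\FF_q$, $n=\dim_{\FF_q}V$ and $d(x)=\dim_{\FF_q}V^{I_x}$. Thus $d\colon X(k)\to\{0,\dots,n\}$ is a function for which $S=\{x\mid d(x)<n\}$ is finite.

\begin{lemma}\label{count}
Let $(q,n,d)$ be any such triple. For $n=1$ the number of irreducible representations of this type depends only on $q$, $|S|$ and $b_1(X)$. For $n\geq2$ it is $|k|$.
\end{lemma}

\begin{proof}
Put $U=X\setminus S$. There are $(q-1)^{b_1(X)+|S|}$ characters $\pi_1(U)\to\FF_q^\times$, so the case $n=1$ follows by inclusion and exclusion. Let $n\geq2$. There are at most $|k|$ representations altogether. Put $G=\SL_n(\FF_q)$, and let $\lambda\colon\SL_n\to\SL_n$ be the Lang map, an \'etale $G$-torsor.

For $x\in S$ choose a map $I_x\to G$ whose invariants in $\FF_q^n$ have dimension $d(x)$. If $d(x)>0$, map $I_x$ onto the group generated by a unipotent matrix with $d(x)$ Jordan blocks. If $d(x)=0$, map it onto the elements of norm one in $\FF_{q^n}^\times$. Since $\SL_n$-torsors over a field are trivial, the resulting $G$-torsor over the completion $K_x$ is the fiber of $\lambda$ over a matrix in $\SL_n(K_x)$. By Krasner's lemma all nearby matrices give the same torsor.

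Fix distinct points $c_1,c_2\in U$. As $X$ is affine, the ideal of $c_1$ in $\CO(U)$ is dense in $\prod_{x\in S}K_x$. Writing the local matrices as products of elementary ones, we find $A\in\SL_n(\CO(U))$ with $A(c_1)=1$ which gives the chosen torsor at every $x\in S$. Let $\varphi\in\CO(X)$ vanish at $c_2$ and to high order along $S$, with $\varphi(c_1)=1$. Let $e_1,\dots,e_N\colon\mathbb A^1\to\SL_n$ be the root subgroups. The matrices
\[
A_a=A\cdot e_1(a_1\varphi)\cdots e_N(a_N\varphi),\qquad a\in k^N,
\]
all give the chosen local torsors.

Let $U_1\to U$ be a connected finite \'etale cover, and pull $\lambda$ back to $U_1\times\mathbb A^N$ along this family. Above $c_1$ the coordinate axes map onto the root subgroups, so the monodromy contains every $e_i(\FF_q)$. Hence the total space is connected. Above $c_2$ the torsor is trivial, which gives a section over $\mathbb A^N$. The generic fiber over $\mathbb A^N$ is therefore geometrically connected. So for general $a$, the torsor $A_a^*\lambda$ is connected over $U_1$.

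The set $k^N$ is not a union of fewer than $|k|$ proper closed subsets. Given fewer than $|k|$ local systems on $U$, we can thus choose $a$ such that $A_a^*\lambda$ is connected over $U$ and over a cover trivializing each of them. The associated representation $\FF_q^n$ differs from all of them. It has type $(q,n,d)$, because $G$ generates $M_n(\FF_q)$ as a ring.
\end{proof}

\begin{theorem}\label{affine}
Let $X$ and $Y$ be affine curves over $k$ and $k'$. Suppose that $|k|=|k'|$, that their normalizations have the same first Betti number, and that for each $b\geq2$ they have the same number of points with $b$ branches. Then $D(X)$ and $D(Y)$ are equivalent.
\end{theorem}

\begin{proof}
Choose a bijection $h\colon\Gamma(k)\to\Gamma'(k')$ between the normalizations which matches the fibers over $X$ with the fibers over $Y$. By Lemma \ref{count} there is a bijection between the irreducible representations which preserves types with respect to $h$. By Proposition \ref{hereditary} and Lemma \ref{AS}(b), these bijections extend to an isomorphism of species. Theorems \ref{species} and \ref{RH} give an equivalence $D(\Gamma)\to D(\Gamma')$ taking $\delta_v$ to $\delta_{h(v)}$.

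As in Section 2, this induces an equivalence $V\mapsto V'$ between the categories of representations. Since $V^{I_v}=\Ext^1(\delta_v,j_!V)$, it comes with functorial isomorphisms $V^{I_v}\cong V'^{I_{h(v)}}$. A constructible sheaf on $X$ is the same as a representation $V$ together with finite vector spaces $G_x$ and maps $G_x\to\bigoplus_{v|x}V^{I_v}$, almost all of which are bijective. Hence $\Sh(X)$ and $\Sh(Y)$ are equivalent. Finally $D(X)=D^b(\Sh(X))$, because every \'etale $\FF_p$-sheaf is the union of its constructible subsheaves.
\end{proof}

\section{The reconstruction theorem for Cartier crystals}

\begin{proof}[Proof of the theorem of the introduction]
By Theorem \ref{RH} we may work with $D(X)$ and $D(Y)$. Part (c) is Corollary \ref{formal}(a). An isomorphism of perfections identifies the \'etale sites, which gives one implication in (a). The other, with the statement on supports, is Theorem \ref{higher} in dimension at least two and Theorem \ref{proper} for proper curves. In (b) the conditions are sufficient by Theorem \ref{affine}. They are necessary by Proposition \ref{homeo} and Lemma \ref{invariants}, whose part (c) we apply to the inverse equivalence.
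\end{proof}

\begin{corollary}
Let $X$ be a variety of positive dimension which is not an affine curve. Among varieties over algebraically closed fields of characteristic $p$, the scheme $X^{\perf}$ is determined by each of the abelian categories $\Crys(X)$, $\Perv(X)$ and $\Sh(X)$, and by the \'etale topos of $X$. Among smooth proper curves, the scheme $X$ itself is determined by the species of $\Crys(X)$.
\end{corollary}

\begin{proof}
Each of the three abelian categories determines $D(X)$. The topos determines $\Sh(X)$ as its category of Noetherian $\FF_p$-modules. For a smooth curve the species determines $\Crys(X)$, by Proposition \ref{hereditary} and Theorem \ref{species}. Smooth proper curves with isomorphic perfections differ by an isomorphism of ground fields and a Frobenius twist, so they are isomorphic as schemes.
\end{proof}

\begin{example}
Two elliptic curves over $k$ have equivalent categories of Cartier crystals if and only if an automorphism of $k$ takes one $j$-invariant to the other. After removing the origin, all elliptic curves, ordinary or supersingular, have the same category as $\mathbb P^1\setminus\{0,1,\infty\}$.
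\end{example}

\end{document}
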